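# Kac's positivity conjecture for arbitrary representations of reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kac's conjecture, now a theorem, says that absolutely indecomposable representations of a quiver over $\mathbb F_q$ are counted by a polynomial with non-negative coefficients. We prove the corresponding statement, in large characteristic, for every representation of every split reductive group. We also prove positivity for the total number of rational orbits, extend Mozgovoy's refined positivity theorem, and prove purity of generic additive character varieties.

## 1. Introduction

### Known results

Kac [Kac] showed that the number of absolutely indecomposable representations of a quiver over $\mathbb F_q$, of a given dimension vector, is a polynomial in $q$. He conjectured that its coefficients are non-negative. Crawley-Boevey and Van den Bergh [CV] proved this for indivisible dimension vectors. Mozgovoy [Mo] proved it for quivers with a loop at every vertex, in a refined form indexed by multipartitions. Hausel, Letellier and Rodriguez-Villegas [HLV] proved it for all quivers. Other proofs are in [Da, DGT].

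These theorems concern a product of general linear groups acting on a sum of Hom spaces. Less is known for other actions.

- Higman [Hi] proved that the number of orbits of a product of general linear groups on a rational representation is polynomial on residue classes of $q$. His theorem says nothing about signs.
- Jakob and Yun [JY] gave a cohomological formula for the number of absolutely indecomposable $G$-bundles on a curve.
- Giannini, Kamgarpour, Nam and Whitbread [GKNW] introduced reductive analogues of the Kac polynomials of comet-shaped quivers. They conjectured positivity and checked many cases of rank at most 6 by computer. See also [Na].
- Cohomological integrality has been extended from quivers to reductive quotient stacks [He, BD+].

To my knowledge, no positivity theorem was known for orbit counts in a general representation.

### New results

Let $G$ be a split connected reductive group over $\mathbb Z$. Let $V$ be any representation of $G$ on a free $\mathbb Z$-module of finite rank, and put
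$$X=V\times G/P_1\times\dots\times G/P_h\qquad(h\ge0),$$
where the $P_i$ are standard parabolic subgroups. Write $k=\overline{\mathbb F}_q$, and let $F$ be the Frobenius map. The *rank* of an orbit is the dimension of a maximal torus of its stabilizer.

**Theorem A.** *There are an integer $N\geq1$ and polynomials $A_0,A_1,\dots$ and $M$ in $\mathbb N[t]$ with the following properties.*

*(a) For every $q$ prime to $N$, the number of $F$-stable $G(k)$-orbits of rank $r$ in $X(k)$ is $A_r(q)$. If $h>0$ and $G$ has a factor of type $E_8$, we also assume $q\equiv1 \pmod 3$.*

*(b) For every $q\equiv 1\pmod N$, the number of $G(\mathbb F_q)$-orbits in $X(\mathbb F_q)$ is $M(q)$.*

For quiver representations, stabilizers are connected and the rank is the number of indecomposable summands. Thus $A_1$ is the Kac polynomial, and (a) contains the positivity theorem of [HLV]. Theorem A applies equally to tensors of any format, forms of any degree, algebra structures on a vector space, orthogonal and symplectic quiver representations, and representations of exceptional groups.

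Section 8 shows that positivity fails in (a) if one counts rational orbits instead, and fails in (b) on other residue classes. The integer $N$ is not made explicit.

Theorem 5 below gives a polynomial $A(\Gamma,X;t)\in\mathbb N[t]$ counting orbits of rank zero for disconnected groups $\Gamma$ as well. For a nilpotent $e\in\mathfrak g_{\overline{\mathbb Q}}$, let $C_e$ be a Levi factor of its centralizer. Let $T_e\subset C_e$ be a maximal torus and put $N_e=N_{C_e}(T_e)$.

**Theorem B.** *If $X=\mathfrak g\oplus U$ for a representation $U$, then*
$$A_0(t)=\sum_e t^{\dim T_e}A(N_e,U^e;t),$$
*where $e$ runs over the nilpotent orbits and $U^e=\ker(e|_U)$. Each summand lies in $\mathbb N[t]$. For a quiver with a loop at every vertex, the summands are the refined Kac polynomials of [Mo, Theorem 5.1].*

Finally, let $s_1,\dots,s_n\in\mathfrak t(\mathbb F_q)$, with $n\ge1$, be regular elements of a split Cartan subalgebra. Assume that $\sum s_j\in[\mathfrak g,\mathfrak g]$. Assume also that $\sum w_js_j\notin[\mathfrak l,\mathfrak l]$ for all Weyl group elements $w_j$ and all proper Levi subalgebras $\mathfrak l\supset\mathfrak t$. The *generic additive character variety* of genus $g$ is
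$$\Big\{(a_i,b_i,c_j)\in\mathfrak g^{2g}\times\prod_j Gs_j\ :\ \sum_i[a_i,b_i]+\sum_jc_j=0\Big\}/\!\!/G .$$

**Theorem C.** *If the characteristic is large in terms of $G,g,n$, then $H^i_c$ of this variety is pure of weight $i$. Hence its counting polynomial has non-negative coefficients.*

This proves [GKNW, Conjecture 9] in large characteristic.

### Sources of the method

Counting through a generic moment map fibre, and deforming that fibre to prove purity, is due to [CV] and Nakajima's appendix to it. The use of a sign-isotypic component is due to [HLV], and the Grothendieck–Springer family is used in [DGT]. Counting geometric orbits with unipotent connected stabilizer follows [JY], where an analogue of formula (4) below is proved for $G$-bundles.

In those settings, maximal tori of stabilizers are connected centres of Levi subgroups. This fails for general $V$, and we use Möbius inversion over a larger family of tori. To reach all orbits we also work with disconnected groups and with an algebraic version of Segal's Cartan subgroups [Se].

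## 2. Preliminaries

### Standard pairs

Let $R$ be the ring of integers of a number field with an integer $N$ inverted. We enlarge $N$ finitely many times. A *standard pair* $(\Gamma,X)$ over $R$ consists of the following.

- A smooth affine group scheme $\Gamma$ whose identity component $G$ is split reductive, with split maximal torus and Borel subgroup $T\subset B$. Every component of $\Gamma$ is required to contain an $R$-point normalizing $T$ and $B$.
- A $\Gamma$-scheme $X$ which, as a $G$-scheme, is a finite disjoint union of schemes $V\times Y$. Here $V$ is a representation and $Y$ is a product of partial flag varieties of $G$.

A finite field $\mathbb F_q$ equipped with a map $R\to\mathbb F_q$ is called *admissible*. If $G$ has a factor $E_8$ and some $Y$ is not a point, we also require $q\equiv1\pmod 3$.

Let $W$ be the Weyl group of $G$. Fix a finite set $\Sigma=-\Sigma$ of nonzero characters of $T$ that is stable under $N_\Gamma(T)$, spans $X^*(T)_{\mathbb Q}$, and contains the roots and the nonzero weights of each $V$.

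A subtorus of $T$ is *special* if it is the identity component of $\bigcap_{\alpha\in\Sigma'}\ker\alpha$ for some $\Sigma'\subset\Sigma$. Its $G$-conjugates are also called special. This is consistent, because $G$-conjugate subsets of $T$ are $W$-conjugate.

Choose $N$ so that the following hold in every characteristic $p\nmid N$.

1. Each subset of $\Sigma$ has the same rank modulo $p$ as over $\mathbb Q$.
2. All stabilizers of $G$ on $X$, and of $G$ and $G\times\mathbb G_m$ on the variety $Z$ of §4, are smooth and have component groups of order prime to $p$.
3. The prime $p$ exceeds the number of roots plus the number of special subtori of $T$. It is also large enough, in terms of the root datum, for the results quoted below.

Condition 2 can be arranged because the locus of non-smooth stabilizers is constructible and misses characteristic zero, and the number of components is bounded in a family of finite type.

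For $y\in\mathfrak g$, let $X^y$ be the zero set of the vector field defined by $y$. For $D\subset T$, let $\Sigma_D=\{\alpha\in\Sigma:\alpha|_D=1\}$.

**Lemma 1.** *Over $k$ the following hold.*

*(a) The group $L=C_G(D)^\circ$ and the fixed locus $X^D$ depend only on $\Sigma_D$. Each component of $X^D$ is the product of some $V^D$ with partial flag varieties of $L$.*

*(b) Every maximal torus of a stabilizer $G_x$ is special.*

*(c) For $s\in\mathfrak t$ there is a smallest special $S(s)\subset T$ whose Lie algebra contains $s$. It satisfies $X^s=X^{S(s)}$ and $C_G(s)^\circ=C_G(S(s))$.*

*Proof.* (a) The claims for $L$ and $V$ are clear. Each component of $(G/P)^D$ is projective and $T$-stable, so it contains a point $wP$ with $w\in W$. The orbit $LwP/P$ is a partial flag variety of $L$. Its tangent space at $wP$ is the whole $D$-fixed part of the tangent space of $G/P$. Hence it is open and closed in $(G/P)^D$.

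(b) Conjugate the maximal torus $S$ into $T$. By (a), the torus $(\bigcap_{\alpha\in\Sigma_S}\ker\alpha)^\circ\supset S$ fixes $x$, so it equals $S$.

(c) Let $\Sigma_s=\{\alpha\in\Sigma:d\alpha(s)=0\}$ and $S(s)=(\bigcap_{\alpha\in\Sigma_s}\ker\alpha)^\circ$. By condition 1, this is the smallest special subtorus whose Lie algebra contains $s$, and $\Sigma_{S(s)}=\Sigma_s$. The argument for (a) applies to $s$ and gives the same fixed locus and connected centralizer. ∎

### Results used

Here $F$ is any Frobenius map over $\mathbb F_q$. We write $\mathcal N(K)$ for the nilpotent elements of $\operatorname{Lie}K$, and $\epsilon_K=(-1)^{\mathbb F_q\text{-rank of }K}$. Green functions $Q^L_{T'}$ are viewed as functions on $\mathcal N(L)^F$ by the exponential map. We identify $\mathfrak t'^*$ with $(\mathfrak g^*)^{T'}$ and fix a nontrivial additive character $\psi$ of $\mathbb F_q$.

**(F0)** By Lang's theorem, an $F$-stable orbit $Kx$ of a connected group $K$, with $K_x^\circ$ unipotent, has $|K^F|q^{-\dim K_x}$ rational points.

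**(F1)** Let $K$ be a connected linear group of rank $r$ whose Cartan subgroups have dimension $c$. Then $|\mathcal N(K)^F|=q^{\dim K-r}$, and $K$ has $q^{\dim K-c}$ maximal tori stable under $F$. For reductive $K$ see [Sp2, St]. The general case follows by dividing by the unipotent radical.

**(F2)** For connected reductive $L$ and $e\in\mathcal N(L)^F$, we have $\sum_{T'}|T'^F|\,Q^L_{T'}(e)=|L^F|$, where the sum is over all $F$-stable maximal tori [DL, 7.14].

**(F3)** (Springer, Kazhdan, Letellier [Sp1; Kaz; Le, Theorem 7.3.3].) Let $T'\subset G$ be an $F$-stable maximal torus and let $\xi\in(\mathfrak t'^*)^F$ be regular. Let $y=s+e$ be a Jordan decomposition in $\mathfrak g^F$, and put $L=C_G(s)^\circ$. Then
$$\sum_{\eta\in G^F\xi}\psi\langle\eta,y\rangle=\frac{\epsilon_G\epsilon_{T'}\,q^{\dim G/B}}{|L^F|}\sum_{g\in G^F,\ g^{-1}s\in\mathfrak t'}Q^L_{gT'g^{-1}}(e)\,\psi\langle\xi,g^{-1}s\rangle .$$

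**(F4)** Let $L$ be split, simple and adjoint, in good characteristic. The unipotent classes of $L(\mathbb F_q)$ within each geometric class can be labelled independently of $q$. Their sizes, and their numbers of fixed points on each $(L/P)(\mathbb F_q)$, are polynomials in $q$. The only exception is the geometric class $E_8(b_6)$, for which this holds on $q\equiv1\pmod3$. See [Sh, §§5–6] and [GR, §§2–3].

**Lemma 2.** *Let $\mathbb F_q$ be admissible, let $S\subset T$ be special, and put $L=C_G(S)$. Then*
$$\sum_{e\in\mathcal N(L)(\mathbb F_{q^j})}Q_T^L(e)\,|(X^S\cap X^e)(\mathbb F_{q^j})|$$
*is a polynomial in $q^j$ for $j\ge1$.*

*Proof.* The value $Q^L_T(e)$ counts the rational fixed points of $e$ on the flag variety of $L$. The dimension of the kernel of $e$ on $V^S$ depends only on the geometric orbit of $e$. So the claim follows from Lemma 1(a) and (F4), applied to the simple factors of the adjoint group of $L$, unless $L$ has a factor $E_8$ and $q\not\equiv1\pmod3$.

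In that case every $Y$ is a point. We then need only that $\sum_{e\in O}Q_T^L(e)$ is polynomial for each geometric orbit $O$, and we may take $L$ simple. For the one exceptional orbit, subtract the other orbits from the total. The total is $|(L/B_L)(\mathbb F_{q^j})|\,q^{j\dim L/B_L}$, where $B_L=B\cap L$. ∎

## 3. Counting orbits of rank zero

Assume that $X$ is connected, and put $d=\dim X-\dim B$. In this section $F$ may be the standard Frobenius composed with any element of $\Gamma(\mathbb F_q)$ normalizing $T$ and $B$. Let $a(F)$ be the number of $F$-stable $G$-orbits of rank zero. Let $\mu:T^*X\to\mathfrak g^*$ be the moment map.

The letters $S,S'$ range over $F$-stable special tori of $G$, and $L_S=C_G(S)$. Define integers $m(S)$ recursively by
$$\sum_{S'\subset S}m(S')=\begin{cases}1&S=1,\\0&S\ne1.\end{cases}\tag{1}$$

For a maximal torus $T'$, call $\xi\in\mathfrak t'^*$ *generic* if it is regular and is nonzero on the Lie algebra of every nontrivial special subtorus of $T'$. This excludes fewer than $p$ proper subspaces. So if $T'$ is $F$-stable, there is an $F$-fixed generic $\xi$. Choose one and set
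$$\kappa(T')=|\mu^{-1}(\xi)^F|/|T'^F|.$$
Let $T_w$ denote the $F$-stable maximal torus obtained by twisting $T$ by $w\in W$.

**Proposition 3.** *We have*
$$a(F)=\frac1{|G^F|}\sum_Sm(S)\sum_{e\in\mathcal N(L_S)^F}|(X^S\cap X^e)^F|,\tag{2}$$
$$\epsilon_G\epsilon_{T'}\kappa(T')=q^d\sum_{S\subset T'}\frac{m(S)}{|L_S^F|}\sum_{e\in\mathcal N(L_S)^F}Q^{L_S}_{T'}(e)\,|(X^S\cap X^e)^F|,\tag{3}$$
$$a(F)=\frac{q^{-d}}{|W|}\sum_{w\in W}\operatorname{sgn}(w)\,\kappa(T_w).\tag{4}$$

*Proof of (2).* Fix $x\in X^F$. Let $H=G_x^\circ$ have rank $r$ and Cartan subgroups of dimension $c$. Since $G_x$ is smooth, the contribution of $x$ to the double sum is
$$\sum_{S\subset H}m(S)\,|\mathcal N(C_H(S))^F|.$$
The group $C_H(S)$ is connected and has the same $r$ and $c$ as $H$. By (F1), $|\mathcal N(C_H(S))^F|$ is $q^{c-r}$ times the number of $F$-stable maximal tori $T_H$ of $H$ containing $S$. The contribution is therefore
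$$q^{c-r}\sum_{T_H}\sum_{S\subset T_H}m(S).$$
Each $T_H$ is special by Lemma 1(b). By (1), the contribution is $0$ if $r>0$ and $q^{\dim H}$ if $r=0$. Now (F0) gives (2).

*Proof of (3).* The map $\mu$ is linear on cotangent fibres. Hence, for $y\in\mathfrak g^F$,
$$\sum_{z\in(T^*X)^F}\psi(-\langle\mu(z),y\rangle)=q^{\dim X}|(X^y)^F|.$$
Fourier inversion, summed over the $|G^F|/|T'^F|$ elements of $G^F\xi$, gives
$$\kappa(T')=\frac{q^{\dim X-\dim G}}{|G^F|}\sum_{y\in\mathfrak g^F}|(X^y)^F|\sum_{\eta\in G^F\xi}\psi\langle\eta,y\rangle.$$
We have $X^{s+e}=X^s\cap X^e$, since $\operatorname{Lie}G_x$ is closed under Jordan decomposition. Insert (F3) and replace $y$ by $gy$, which cancels the factor $|G^F|$. By Lemma 1(c), we obtain (3) with $m(S)$ replaced by
$$m'(S)=\sum_{s\in\mathfrak t'^F,\ S(s)=S}\psi\langle\xi,s\rangle .$$
The sum $\sum_{S'\subset S}m'(S')$ is the sum of $\psi\langle\xi,\cdot\rangle$ over $(\operatorname{Lie}S)^F$. By genericity it vanishes unless $S=1$. So $m'$ satisfies (1), and $m'=m$.

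*Proof of (4).* Multiply (3) by $|T'^F|/|G^F|$ and sum over all $F$-stable maximal tori $T'$. Those containing $S$ are the $F$-stable maximal tori of $L_S$. By (F2) and (2), the right side becomes $q^da(F)$. On the left, this weighted sum over tori is the average over the $T_w$, and $\epsilon_G\epsilon_{T_w}=\operatorname{sgn}(w)$. ∎

## 4. Purity

From now on $F$ is the standard Frobenius. Fix a prime $\ell\mid N$. Cohomology is taken over $k$ with coefficients in $\mathbb Q_\ell$. For a separated Deligne–Mumford stack it agrees with that of the coarse space.

Let $X=V\times Y$, where $Y$ has $h$ factors. Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $B$, and consider
$$\tilde{\mathfrak g}=\{(gB,\eta)\in G/B\times\mathfrak g^*:(g^{-1}\eta)|_{\mathfrak u}=0\}\longrightarrow\mathfrak t^*,\qquad(gB,\eta)\mapsto(g^{-1}\eta)|_{\mathfrak t}.$$
This map is smooth. Its fibres are twisted cotangent bundles of $G/B$, with moment map $\eta$. Over the regular locus it is the trivial family with fibre $G/T$, and the fibre over $\xi$ maps isomorphically onto $G\xi$.

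Fix $n\ge1$, put $\mathfrak a=(\mathfrak t^*)^n$, and define
$$Z=\Big\{(z,(g_jB,\eta_j)_j)\in T^*X\times\tilde{\mathfrak g}^n:\mu(z)=\sum_j\eta_j\Big\},\qquad\nu:Z\to\mathfrak a.$$
Let $\mathfrak a^\circ$ consist of the tuples of regular elements $\xi_j$ such that no sum $\sum w_j\xi_j$, with $w_j\in W$, vanishes on the Lie algebra of a nontrivial special subtorus of $T$.

**Proposition 4.** *Let $f:[\nu^{-1}(\mathfrak a^\circ)/G]\to\mathfrak a^\circ$ be the induced map. Its source is a separated Deligne–Mumford stack, and the sheaves $R^if_!\mathbb Q_\ell$ are constant over $k$. For $\xi\in\mathfrak a^\circ(\mathbb F_q)$, the group $H^i_c(f^{-1}(\xi))$ is pure of weight $i$.*

*Proof.* **Step 1: stability.** The variety $Z$ is closed in $E\times\mathcal Y$, where
$$E=V\oplus V^*\oplus(\mathfrak g^*)^{h+n},\qquad\mathcal Y=Y\times(G/B)^n.$$
Lemma 1 applies to $E\times\mathcal Y$. So a point fixed by a nontrivial torus is conjugate to a point fixed by a nontrivial special $S\subset T$. At such a point, $\mu(z)$ vanishes on $\operatorname{Lie}S$. Also $g_j\in C_G(S)w_jB$ for some $w_j$, so $\eta_j$ agrees with $w_j\xi_j$ on $\operatorname{Lie}S$. Hence no point over $\mathfrak a^\circ$ is fixed by a nontrivial torus.

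Choose a very ample $G$-linearized line bundle on $\mathcal Y$ whose weight at every $T$-fixed point is nontrivial on every nontrivial special $S\subset T$. This is possible: the weight defining the bundle on the last factor $G/B$ need only avoid finitely many proper affine subspaces. Let $Z^{ss}$ be the semistable locus.

Every component of $\mathcal Y^S$ contains a $T$-fixed point, so $S$ acts nontrivially on the fibre at every point of $\mathcal Y^S$. Hence no semistable point is fixed by a nontrivial torus. Closed orbits in $Z^{ss}$ are affine, so their stabilizers are reductive [Ri], and therefore finite. Every orbit closure contains a closed orbit. Thus all orbits in $Z^{ss}$ are closed with finite stabilizers, and semistability equals stability.

Suppose a point is unstable. Apply the Hilbert–Mumford theorem [Ke, Theorem 1.4] to the product of $E$ with the affine cone over $\mathcal Y$. It gives a nontrivial cocharacter along which the point has a limit in $Z$. The limit is fixed by that cocharacter and lies in the same fibre of $\nu$. Therefore $\nu^{-1}(\mathfrak a^\circ)\subset Z^{ss}$.

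Put $\mathcal M=[Z^{ss}/G]$. By condition 2 it is a Deligne–Mumford stack, and by geometric invariant theory $\pi:\mathcal M\to E/\!\!/G$ is proper. A moment map is a submersion wherever the infinitesimal stabilizer vanishes. Applying this to $\mu-\sum\eta_j$, fibrewise over $\mathfrak a$, shows that $\nu:\mathcal M\to\mathfrak a$ is smooth.

**Step 2: local constancy.** Let $\mathbb G_m$ act with weight 1 on $V\oplus V^*$, with weight 2 on $(\mathfrak g^*)^{h+n}$, and trivially on $\mathcal Y$. This action commutes with $G$ and preserves $Z^{ss}$. It contracts $E/\!\!/G$ to its vertex $o$, and $\nu$ has weight 2. Define
$$\overline{\mathcal M}=\big[\{(b,u,\xi)\in\mathcal M\times\mathbb A^1\times\mathfrak a:\ \nu(b)=u^2\xi,\ (\pi(b),u)\neq(o,0)\}\big/\mathbb G_m\big],$$
where $t(b,u,\xi)=(tb,tu,\xi)$. This is a Deligne–Mumford stack, again by condition 2.

The stack $\mathbb P=[((E/\!\!/G)\times\mathbb A^1\smallsetminus\{(o,0)\})/\mathbb G_m]$ is closed in a weighted projective stack. Since $\overline{\mathcal M}$ is proper over $\mathbb P\times\mathfrak a$, it is proper over $\mathfrak a$. The expression in braces is smooth over $\mathbb A^1\times\mathfrak a$, being open in a base change of $\nu$. Thus $\overline{\mathcal M}$ and its divisor $u=0$ are both smooth and proper over $\mathfrak a$. The complement of the divisor is $\mathcal M$.

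Smooth and proper base change applies to these two stacks. Indeed, their coarse spaces are étale locally quotients of smooth $\mathfrak a$-schemes by finite groups. On such a quotient $\mathbb Q_\ell$ is a summand of the direct image of $\mathbb Q_\ell$ under the finite quotient map, and hence is locally acyclic. The long exact sequence of the pair now shows that $\mathcal H^i=R^i\nu_!\mathbb Q_\ell$ is lisse on $\mathfrak a$.

**Step 3: constancy.** Pull $\mathcal H^i$ back to $\mathbb A^1\times\mathfrak a$ along $(u,\xi)\mapsto u^2\xi$ and along $(u,\xi)\mapsto\xi$. By equivariance the two pullbacks are isomorphic where $u\ne0$. An isomorphism of lisse sheaves on a dense open subset of a normal variety extends to the whole variety. Restricting to $u=0$ shows that $\mathcal H^i$ is constant over $k$.

In particular, for rational $\xi$, restriction of global sections identifies $H^i_c(\mathcal M_\xi)$ with $H^i_c(\mathcal M_0)$, compatibly with $F$.

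**Step 4: weights.** The cohomology of a $\mathbb G_m$-equivariant complex on the cone $E/\!\!/G$ equals its stalk at $o$; this is the contraction lemma [Sp3]. Since $\pi$ is proper,
$$H^i(\mathcal M_0)=H^i(\mathcal M_0\cap\pi^{-1}(o)).$$
By Deligne's bounds [De2], the right side has weights at most $i$ by properness, and the left side has weights at least $i$ by smoothness. Poincaré duality then shows that $H^i_c(\mathcal M_0)$ is pure of weight $i$. ∎

**Proof of Theorem C.** In large characteristic $\mathfrak g$ is the direct sum of its centre and $[\mathfrak g,\mathfrak g]$. The centre contributes an affine space factor, so we may assume that $G$ is adjoint.

Take $X=\mathfrak g^g$, let $\Sigma$ be the set of roots, and identify $\mathfrak g^*$ with $\mathfrak g$. The special tori are the connected centres of Levi subgroups. The genericity hypothesis therefore says that $\xi=(-s_j)_j$ lies in $\mathfrak a^\circ$. The character variety is the coarse space of $f^{-1}(\xi)$, so it is pure by Proposition 4.

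It has a counting polynomial over $\mathbb F_{q^2}$ by [GKNW, Theorem 6]. By purity, the coefficient of $t^j$ in that polynomial is $\dim H^{2j}_c$. ∎

## 5. Positivity in rank zero

**Theorem 5.** *Let $(\Gamma,X)$ be a standard pair. After enlarging $N$, there is $A(\Gamma,X;t)\in\mathbb N[t]$ such that, for every admissible $\mathbb F_q$, the number of $F$-stable $\Gamma(k)$-orbits of rank zero in $X(k)$ is $A(\Gamma,X;q)$.*

*Proof.* Treat each $\Gamma$-orbit of components of $X$ separately, and replace $\Gamma$ by the stabilizer of one component. We may thus assume that $X$ is connected.

Write $\widetilde W=N_\Gamma(T)/T=W\rtimes\Pi$, where $\Pi\cong\Gamma/G$ is the stabilizer of $B$. Define a character of $\widetilde W$ by $\varepsilon(w\gamma)=\operatorname{sgn}(w)$ for $w\in W$ and $\gamma\in\Pi$.

Take $n=1$ in §4. Then $\mathfrak a^\circ$ is the set of generic elements of $\mathfrak t^*$, and $f$ is the map
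$$[\mu^{-1}(\mathfrak a^\circ)/T]\to\mathfrak a^\circ .$$
In this form it is defined over $R$ and is $\widetilde W$-equivariant. Therefore
$$\mathsf H^i=H^0(\mathfrak a_k^\circ,R^if_!\mathbb Q_\ell)$$
carries commuting actions of $\widetilde W$ and $F$.

By generic base change [De1, Théorème 1.9], after enlarging $N$ the spaces $\mathsf H^i$ are the geometric stalks of a lisse sheaf on $\operatorname{Spec}R$ with a $\widetilde W$-action. So the multiplicity $b_i$ of $\varepsilon$ in $\mathsf H^i$ does not depend on the admissible field.

For $v\in\widetilde W$, choose a rational representative $\dot v$ and a generic $\xi$ fixed by $vF$. By Proposition 4, the restriction map $\mathsf H^i\to H^i_c(f^{-1}(\xi))$ is an isomorphism. It commutes with $vF$. The trace formula gives
$$\kappa_v:=\frac{|\mu^{-1}(\xi)^{\dot vF}|}{|T^{vF}|}=\sum_i(-1)^i\operatorname{tr}\big((vF)^*,\mathsf H^i\big).\tag{5}$$

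We next determine the eigenvalues of $F^*$. Apply (5) with $v=1$ over all the fields $\mathbb F_{q^j}$. All subtori of $T$ are $F$-stable, so the numbers $m(S)$ in (3) do not depend on $j$. By (3) and Lemma 2,
$$\sum_i(-1)^i\operatorname{tr}\big((F^*)^j,\mathsf H^i\big)$$
is a rational function of $q^j$. Its values are integers, since by (F0) they count $F^j$-stable $T$-orbits. Hence it is a polynomial in $q^j$.

By purity, eigenvalues in different degrees cannot cancel. Linear independence of the functions $j\mapsto\lambda^j$ then shows that every eigenvalue is an integral power of $q$. Thus $\mathsf H^i=0$ for odd $i$, and the only eigenvalue of $F^*$ on $\mathsf H^{2i}$ is $q^i$. Since $v^*$ commutes with $F^*$, formula (5) becomes
$$\kappa_v=\sum_iq^i\operatorname{tr}(v^*,\mathsf H^{2i}).$$

The finite group $\Pi$ acts on the set of $G$-orbits of rank zero and commutes with $F$. By Burnside's counting argument, the number of $F$-stable $\Gamma$-orbits of rank zero is $|\Pi|^{-1}\sum_{\gamma\in\Pi}a(\dot\gamma F)$. For the Frobenius map $\dot\gamma F$, Lang's theorem identifies $\kappa(T_w)$ with $\kappa_{w\gamma}$. By (4), the number we want is
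$$\frac{q^{-d}}{|\widetilde W|}\sum_{v\in\widetilde W}\varepsilon(v)\kappa_v=\sum_ib_{2i}\,q^{i-d}.$$
This Laurent polynomial has non-negative integer coefficients. It takes integer values at arbitrarily large integers $q$, so it has no negative powers. ∎

## 6. Proof of Theorem A

Here $G$ and $X$ are as in the introduction.

### Part (a)

Let $S\subset T$ be special. The group $N_G(S)$ is generated by $C_G(S)$ and representatives of the stabilizer of $S$ in $W$. By Lemma 1(a), $(N_G(S)/S,X^S)$ is a standard pair over $\mathbb Z[1/N]$.

Maximal tori of $G_x$ are conjugate. Hence the $G$-orbits whose stabilizer has a maximal torus conjugate to $S$ correspond bijectively to the $N_G(S)/S$-orbits of rank zero in $X^S$. The bijection commutes with $F$. By Lemma 1(b) and Theorem 5, part (a) holds with
$$A_r(t)=\sum_{S}A(N_G(S)/S,X^S;t),$$
where $S$ runs over the special subtori of $T$ of dimension $r$, modulo $W$. ∎

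### Part (b)

A *Cartan coset* of a linear algebraic group $H$ is a set $D=sS$, where $s\in H$ is semisimple and $S$ is a maximal torus of $C_H(s)$. For a torus $S$ commuting with $s$, it is equivalent to require that $S$ be a maximal torus of $C_H(D)$.

**Lemma 6.** *If $p\nmid|\pi_0(H)|$, every component of $H$ contains a Cartan coset, and this coset is unique up to $H^\circ$-conjugacy.*

*Proof.* Unipotent elements lie in $H^\circ$. So every component contains a semisimple element, and hence a Cartan coset $D=sS$.

The group $K=C_H(D)^\circ$ is a Cartan subgroup of $C_H(s)^\circ$, so $K=S\times K_u$ with $K_u$ unipotent. The set $D$ is irreducible and generates a diagonalizable group. Therefore $D'=\{t\in D:\mathfrak h^t=\operatorname{Lie}K\}$ is open and dense in $D$.

Consider the conjugation map $H^\circ\times D'K_u\to sH^\circ$. Its differential at $(1,t)$, for $t\in D'$, has image
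$$(\operatorname{Ad}t^{-1}-1)\mathfrak h+\operatorname{Lie}K=\mathfrak h.$$
So the image of the map contains a dense open subset of the component.

Any $y\in D'K_u$ determines $D$: it is the product of the semisimple part $y_s$ with the unique maximal torus of $C_H(y_s)^\circ=K$. For two Cartan cosets in the same component, the two images meet. Hence the cosets are conjugate. ∎

Let $Gx$ be an $F$-stable orbit, with $x$ rational. By Lang's theorem, its rational points split into $G^F$-orbits indexed by the $F$-twisted conjugacy classes of $\pi_0(G_x)$. These are as numerous as the $F$-stable ordinary conjugacy classes. Indeed, both numbers equal $|\pi_0(G_x)|^{-1}$ times the number of pairs $(a,b)$ with $aF(b)a^{-1}=b$.

So $|X^F/G^F|$ is the number of $F$-stable $G$-orbits of pairs $(x,c)$ with $c\in\pi_0(G_x)$. By Lemma 6,
$$|X^F/G^F|=\#\{F\text{-stable }G\text{-orbits of pairs }(x,D):\ D\text{ is a Cartan coset of }G_x\}.\tag{6}$$

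Let $D=sS$ be such a coset. The element $s$ is semisimple in the connected group $C_G(S)$, so we can conjugate $D$ into $T$. Put $\widehat D=\bigcap_{\alpha\in\Sigma_D}\ker\alpha$. This group contains $D$, centralizes $D$, and fixes $x$ by Lemma 1(a). Maximality of $S$ gives $\widehat D^\circ=S$. Thus $D$ belongs to the finite set $\mathcal D$ of connected components of the groups $\bigcap_{\alpha\in\Sigma'}\ker\alpha$, for $\Sigma'\subset\Sigma$.

Choose $N_0$ killing the torsion of every $X^*(T)/\mathbb Z\Sigma'$, and arrange that $N_0\mid N$. Each $D\in\mathcal D$ is a translate of a subtorus $S_D$ by a point of order dividing $N_0$. So the members of $\mathcal D$ are defined over $R=\mathbb Z[\zeta_{N_0},1/N]$. The $W$-set $\mathcal D$ and the sets $\Sigma_D$ are the same in all geometric fibres.

By conjugacy of maximal tori in $C_G(D)^\circ$, the group $N_G(D)$ is generated by $C_G(D)^\circ$ and representatives of the stabilizer of $D$ in $W$. By Lemma 1(a), $(N_G(D)/S_D,X^D)$ is a standard pair over $R$.

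For $x\in X^D$, the set $D$ is a Cartan coset of $G_x$ exactly when the $N_G(D)/S_D$-orbit of $x$ has rank zero. Take $N$ divisible by 3. If $q\equiv1\pmod N$, then $\mathbb F_q$ receives a map from $R$ and is admissible. By (6) and Theorem 5, part (b) holds with
$$M(t)=\sum_{D\in\mathcal D/W}A(N_G(D)/S_D,X^D;t).\qquad∎$$

## 7. Proof of Theorem B

Choose $R$ so that the elements $e$ and the groups $C_e$ are defined over $R$ and each $(N_e,U^e)$ is a standard pair. After enlarging $N$, they specialize to representatives of the nilpotent orbits and to Levi factors of their centralizers. It suffices to show that, for admissible $q$, the orbit of $e$ contributes $q^{r}A(N_e,U^e;q)$ to (2), where $r=\dim T_e$.

Let $e'$ be a rational point of this orbit. Put $K=G_{e'}^\circ$, and let $c$ be the dimension of its Cartan subgroups. The tori $S$ that occur with $e'$ in (2) are those contained in $K$. For these,
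$$|(X^S\cap X^{e'})^F|=q^{\dim C_K(S)}\,|(U^S\cap U^{e'})^F|.$$
By (F1), $q^{\dim C_K(S)}$ is $q^c$ times the number of $F$-stable maximal tori $T'$ of $K$ containing $S$.

Each such $T'$ is special, and so is the connected stabilizer $(T'_u)^\circ$ of any $u\in U$. By (1), the contribution of the orbit is $q^c/|G^F|$ times the number of rational triples $(e',T',u)$ with $u\in U^{e'}$ and $T'_u$ finite.

Let $U_\circ\subset U^e$ be the open set where $T_e$ has finite stabilizer. The triples form the variety $G\times_HU_\circ$, where $H=N_{G_e}(T_e)$. The group $H$ is the semidirect product of $N_e$ with a connected normal unipotent group of dimension $c-r$. Hence
$$G\times_{N_e}U_\circ\to G\times_HU_\circ$$
is $q^{c-r}$-to-one on rational points. By (F0), its source has $|G^F|\,A(N_e,U^e;q)$ rational points. This proves the formula, and Theorem 5 gives positivity of the summands.

Now let $Q$ be a quiver with a loop at every vertex, and obtain $Q'$ by removing one loop at each vertex. For a dimension vector $\alpha$, take $G=\mathrm{GL}_\alpha/\mathbb G_m$. After inverting $\sum\alpha_i$,
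$$\operatorname{Rep}(Q,\alpha)=\mathfrak g\oplus\mathbb A^1\oplus\operatorname{Rep}(Q',\alpha).$$
A nilpotent orbit is given by the numbers $\gamma_{ji}$ of Jordan blocks of size $j$ at vertex $i$. Put $|\gamma|=\sum\gamma_{ji}$, $U_\gamma=\operatorname{Rep}(Q',\alpha)^e$, and $N_\gamma=\prod_{j,i}\mathbb G_m\wr\mathfrak S_{\gamma_{ji}}$. Then $N_e=N_\gamma/\mathbb G_m$.

Mozgovoy's refined polynomials are the coefficients of $(q-1)\operatorname{Log}s$, where
$$s=\sum_\gamma\frac{q^{\dim U_\gamma}\,x^\gamma}{\prod_{j,i}\prod_{b=1}^{\gamma_{ji}}(1-q^{-b})}=\sum_\gamma q^{|\gamma|}\,\#[U_\gamma/N_\gamma](\mathbb F_q)\,x^\gamma .$$
Here $\#$ is groupoid cardinality, and the second equality is Molien's formula for symmetric groups.

A point of $U_\gamma$ defines a graph on the Jordan blocks, with an edge for each nonzero map between blocks. Its $N_e$-orbit has rank zero exactly when this graph is connected. So the connected locus of $[U_\gamma/N_\gamma]$ has cardinality $A(N_e,U_\gamma;q)/(q-1)$. Decomposing graphs into connected components, the exponential formula gives
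$$(q-1)\operatorname{Log}s=\sum_{\gamma\ne0}q^{|\gamma|}A(N_e,U_\gamma;q)\,x^\gamma.$$
Since $\dim T_e=|\gamma|-1$ and the summand $\mathbb A^1$ contributes a factor $q$, these coefficients are the summands in Theorem B. ∎

## 8. Sharpness

Assume $p>5$ in both examples.

**The congruence in Theorem A(b) is needed.** Let $\mathrm{SL}_2$ act on binary quintics, and let $q\equiv\pm1\pmod{15}$. Apart from the identity, two kinds of elements fix a nonzero vector. The $q^2-1$ nontrivial unipotent elements each fix a line. The elements of order 3 or 5 each fix a plane, and form three classes with centralizers of order $q\mp1$. By Burnside's lemma the number of orbits is
$$1+\frac{(q^6-1)+(q^2-1)(q-1)}{q^3-q}+3\,\frac{q^2-1}{q\mp1}=q^3+4q+2\pm3 .$$
For $q\equiv-1\pmod{15}$ the constant term is negative.

**Theorem A(a) fails for rational orbits.** Let $\mathrm{PGL}_2$ act on its five-dimensional irreducible representation. The $q^2$ involutions fix subspaces of dimension 3, and all other nontrivial elements fix lines. Burnside's lemma gives $2q^2+q+1$ rational orbits.

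The $F$-stable geometric orbits of positive rank are $\{0\}$ and the orbits of $c\,x^2y^2$ for $c\in\mathbb F_q^\times$. Each of the latter has stabilizer $N_G(T)$, so it splits into two rational orbits. The number of rational orbits of rank zero is therefore $2q^2-q+2$, which has a negative coefficient.
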